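# Fourier Interpolation without Additive Error

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the reconstruction of a $k$-Fourier-sparse signal $x^*$, with arbitrary real frequencies in $[-F,F]$, from samples of $x^*+g$ on $[0,T]$. Known polynomial-time algorithms have error $C\|g\|_T+\delta\|x^*\|_T$, and they need more samples and more output terms as $\delta$ decreases. The best known ratio is $C=3+\sqrt2+\varepsilon$. We obtain the following results.

- **Relative-error interpolation.** We give a polynomial-time algorithm with error $(1+\varepsilon)\|g\|_T$ and no additive term. It takes $\widetilde O(k/\varepsilon)\log(2+FT)$ nonadaptive samples and outputs $\widetilde O(k/\varepsilon)$ terms with real frequencies, at every signal-to-noise ratio. Like Prony's method, it finds the roots of one polynomial and may output repeated frequencies. Without these two features, an additive term returns, but $\delta$ affects only the running time.
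- **Matching lower bounds.** For $FT\ge(k/\varepsilon)^{O(1)}$, both the number of nonadaptive samples and the output size are optimal up to $\mathrm{polylog}(k/\varepsilon)$ factors.

The main tool is a sparsification theorem whose output size does not depend on the precision. We prove it by gluing approximate annihilating filters in the complex plane.

## 1 Introduction

Recovering a few pure tones from noisy measurements is one of the oldest problems in signal processing. A signal is *$k$-Fourier-sparse* if
$$x^*(t)=\sum_{j=1}^k v_je^{2\pi\mathbf i f_jt},\qquad f_j\in[-F,F].$$
In *Fourier interpolation*, an algorithm samples $x=x^*+g$ on $[0,T]$, where $g$ is arbitrary noise. It must output a sparse signal $y$ with
$$\|y-x^*\|_T\le C\|g\|_T+\delta\|x^*\|_T,\qquad\text{where }\|f\|_T^2=\frac1T\int_0^T|f|^2 .$$
No frequency gap is assumed, so the individual frequencies may be impossible to recover [Moi15].

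Chen, Kane, Price and Song [CKPS16] gave the first polynomial-time algorithm, with a large constant $C$. Gao, Song, Sun, Weinstein and Zhang [GSS+22] reduced the ratio to $3+\sqrt2+\varepsilon$ (see also [CLSY25]). Their algorithm takes $\mathrm{poly}(k,1/\varepsilon,\log(1/\delta))\log(FT)$ samples and outputs $\mathrm{poly}(k,1/\varepsilon,\log(1/\delta))$ frequencies. Liu, Li and Moitra [LLM22] reduced the output to $k\,\mathrm{polylog}(k/\delta)$ frequencies, on a shorter interval and with a polylogarithmic ratio.

For constant $C$, the sample complexity fell to nearly quartic in $k$ [SSWZ23], and then to nearly cubic [CCSW26a, Zha26]. Recently, Cai, Chen, Shao and Wang [CCSW26b] obtained $k\,\mathrm{polylog}(kFT)$ samples and time for constant $C$ and constant $\delta$. Their output is sparse in a Haar–Fourier basis.

In all of these results, precision costs samples and output terms. Filters leak, and clusters of frequencies are replaced by expansions that grow longer as $\delta\to0$. At $\delta=2^{-k}$, the kind of precision needed to resolve a cluster, even a factor $\mathrm{polylog}(1/\delta)$ is a factor $\mathrm{poly}(k)$. Prony's method has no such cost on noiseless data, but it can amplify noise exponentially. We show that one algorithm can be exact on noiseless data and have ratio $1+\varepsilon$ on noisy data.

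### 1.1 Our Results

A signal has *order* at most $D$ if it equals $\sum_jp_j(t)e^{2\pi\mathbf if_jt}$, with real $f_j$ and polynomials $p_j$ satisfying $\sum_j(1+\deg p_j)\le D$. Such signals are limits of $D$-Fourier-sparse signals. We write $\widetilde O(f)=O(f\log^{O(1)}(2f))$, so $\widetilde O(k/\varepsilon)$ hides no dependence on $F$, $T$ or $\delta$.

**Relative-error interpolation.** Our main result improves the interpolation theorem of [GSS+22] in ratio, additive error, sample complexity and output size.

**Theorem 1.1** (Main result; see Theorems 7.4 and 8.2). *Let $x=x^*+g$, where $x^*$ is $k$-Fourier-sparse with frequencies in $[-F,F]$, and let $\varepsilon\in(0,1)$. Each of the following can be done with probability $0.9$ from $\widetilde O(k/\varepsilon)\log(2+FT)$ nonadaptive samples.*

*(a) Using $\mathrm{poly}(k,1/\varepsilon,\log(2+FT))$ operations and the roots of one polynomial of degree at most $k$, output a signal $y$ of order $\widetilde O(k/\varepsilon)$ with*
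$$\|y-x^*\|_T\le(1+\varepsilon)\|g\|_T .$$

*(b) For any $\delta\in(0,1)$, using $\mathrm{poly}(k,1/\varepsilon,\log(2+FT),\log(1/\delta))$ operations and no root finding, output an $\widetilde O(k/\varepsilon)$-Fourier-sparse signal $y$ with*
$$\|y-x^*\|_T\le(1+\varepsilon)\|g\|_T+\delta\|x^*\|_T .$$

**Lower bounds.** These parameters are nearly the best possible.

**Theorem 1.2** (Optimality). *Let $\varepsilon\le1/100$ and $FT\ge(k/\varepsilon)^C$ for a large constant $C$. Any algorithm with the guarantee in (b), even for $\delta=\varepsilon$, must output signals of order $\Omega(k/\varepsilon)$. If it is nonadaptive, it must take $\Omega((k/\varepsilon)\log(FT))$ samples.*

*Moreover, for $k\ge2$, no algorithm with Fourier-sparse output achieves $\delta=0$ with any finite ratio. So the polynomial amplitudes in (a) are necessary.*

**Remark 1.3.** Our running time is a large polynomial and does not compete with [CCSW26b] at constant accuracy. Our success probability is constant, while [GSS+22] states $1-2^{-\Omega(k)}$. We leave open whether the logarithmic factors can be removed and whether nearly linear time is possible.

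## 2 Technical Overview

### 2.1 Sparsification at any precision

The central task is to compress an explicit vector $X$ that lies within an arbitrarily small distance $\eta$ of an unknown $k$-sparse signal. Prony's method finds one filter that annihilates $X$ and expands $X$ over the zeros of that filter. Under noise these zeros are unstable, and they leave the unit circle.

We instead divide the complex plane into cells. Each cell gets its own approximate annihilator, with no zero in that cell. Cauchy's theorem then writes $X$ as an integral of damped exponentials over the cell boundaries. The weight is small wherever a good annihilator exists. This step borrows from the corona and division theorems of complex analysis [Car62, Sko72], and the weight is controlled by a complex version of Capon's spectrum [Cap69].

The damped exponentials of large weight must then be approximated with real frequencies. The logarithm of the approximation error is controlled by a sum of harmonic potentials, one for each chosen frequency. Choosing the frequencies is therefore a covering problem. The true frequencies give a cover of size $\widetilde O(k)$ for every $\eta$, and we find one by rounding a linear program.

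### 2.2 From samples to an explicit signal

We fold the frequency line onto a random time grid with $\mathrm{poly}(k)$ points. A weighted form of Hankel nuclear norm minimization [CC14] fills in the grid from $\widetilde O(k)$ samples. Sparsification then separates the clusters without leakage, and the phase changes between shifted grids locate them. This gives ratio $\mathrm{poly}(k)$.

Next we alternate soft thresholding with sparsification until the ratio is $1+\varepsilon$. Finally, a Prony-type first step brings the signal-to-noise ratio down to $(2+FT)^{\mathrm{poly}(k)}$. Since $\delta$ costs only time, this removes the additive term.

### Paper Organization

Section 3 contains preliminaries. Sections 4 and 5 prove the sparsification theorem in discrete and continuous time. Sections 6 and 7 prove Theorem 1.1(b), and Section 8 proves Theorem 1.1(a). Section 9 proves the lower bounds.

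## 3 Preliminaries

**Notations.** We rescale to $T=1$ and assume $F\ge2$. The norm $\|\cdot\|$ is the $L^2[0,1]$ norm for signals. It is the Euclidean norm for vectors and for the coefficients of polynomials. We write $\mathbb T$ for the unit circle with normalized measure, and $\lesssim$, $\asymp$ hide absolute constants.

The noise is fixed before the samples are drawn. We count exact arithmetic operations, comparisons and evaluations of elementary functions.

### 3.1 Signals of bounded order

**Lemma 3.1** (Energy bounds). *Let $f$ have order at most $D$.*

1. *$\|f\|_\infty\le(\pi D/2)\|f\|$ on $[0,1]$.*
2. *If its frequencies lie in $[-B,B]$, then $\|f'\|\lesssim(B+D^2)\|f\|$.*
3. *On $[s,1-s]$ we have $f(t)=\int a(\xi)e^{2\pi\mathbf i\xi t}\,d\xi$ with $\|a\|_1\le\sqrt{D/s}\,\|f\|$.*

*Proof.* Part 1 is [Erd17, Theorem 2.3], extended by taking limits.

Let $V\ni f$ be the translation-invariant space spanned by the corresponding functions $t^je^{2\pi\mathbf if_it}$, and let $\partial$ be differentiation on $V$. The operator $\partial+\partial^*$ has quadratic form $|v(1)|^2-|v(0)|^2$. So it has rank at most two and norm $O(D^2)$. In a Schur basis, the diagonal entries of $\partial$ have size at most $2\pi B$, and its strictly upper part equals that of $\partial+\partial^*$. This proves part 2.

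For part 3, let $v_i$ be an orthonormal basis of $V$ in $L^2[0,s]$, extended by zero. For $u\in[0,s]$,
$$f(t)=\sum_iv_i(u)\int\overline{v_i(w)}f(t-u+w)\,dw .$$
Averaging over $u$ gives $f=\phi*f$, where $\phi$ is supported on $[-s,s]$ and $\widehat\phi=s^{-1}\sum_i|\widehat v_i|^2$. We have $0\le\widehat\phi\le1$ and $\int\widehat\phi\le D/s$. Take $a=\widehat\phi\cdot\widehat{f1_{[0,1]}}$ and apply Cauchy–Schwarz. ∎

Part 3 is a form of the reproducing filters of [Ost24], and it is close to the analytic sparsity bound of [CCSW26b].

The *grid* of rate $\rho\ge10$ and offset $a\in[0,2]$ consists of the points $t_j=(j+a)/\rho$ for $0\le j<N$. Here $N$ is the largest even integer at most $\rho-2$. Put $\langle f_1,f_2\rangle_a=\rho^{-1}\sum_jf_1(t_j)\overline{f_2(t_j)}$.

**Lemma 3.2** (Grids). *Let $f,f_1,f_2$ have order at most $D$.*

1. *If the frequencies of $f$ lie in an interval of length $B$, then $\|f\|_a^2=(1\pm O((B+D^2)/\rho))\|f\|^2$.*
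2. *If the frequencies of $f_1$ are at distance at least $\Delta$ modulo $\rho$ from those of $f_2$, then $|\langle f_1,f_2\rangle_a|\lesssim D^4\Delta^{-1/2}\|f_1\|\|f_2\|$. The same bound holds for $\langle f_1,f_2\rangle$ if the distance in $\mathbb R$ is at least $\Delta$.*

*Proof.* For part 1, shift the frequencies into $[0,B]$. The Riemann sum error is $O(\|f\|\|f'\|+\|f\|_\infty^2)/\rho$, and Lemma 3.1 applies.

For part 2, the signal $u=f_1\overline{f_2}$ has order at most $D^2$, and $\|u\|_\infty\lesssim D^2\|f_1\|\|f_2\|$. So we may assume $D^2\Delta^{-1/2}\le1/2$.

Let the filter $b$ average $\lceil\rho/\sqrt\Delta\rceil$ consecutive grid values. Its multipliers $\beta_j$ at the frequencies of $u$, listed with multiplicity, satisfy $|\beta_j|\le\Delta^{-1/2}$. The filter $\prod_j(b-\beta_j)/(1-\beta_j)$ annihilates $u$. It has coefficient sum $1$, $\ell_1$ norm $O(1)$ and length $O(D^2\rho/\sqrt\Delta)$. Summing it over all positions inside the grid gives $|\sum_ju(t_j)|\lesssim D^2\rho\Delta^{-1/2}\|u\|_\infty$. For the continuous bound, let $\rho\to\infty$. ∎

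### 3.2 Tools from sparse recovery

The first tool follows the location procedure of [HIKP12].

**Lemma 3.3** (Phase decoding). *Let $m\in[-M,M]$ be an unknown integer. Suppose a query $\beta\in[0,1)$ returns, independently of other queries, a number $w$ with $|w|\le1$ and $\mathbb E|w-e^{2\pi\mathbf im\beta}|\le1/3$. Then $O(\log(M/\gamma))$ nonadaptive queries find $m$ with probability $1-\gamma$, in time $\mathrm{poly}(\log M,1/\gamma)$.*

*Proof.* Let $t=\lceil2+\log_2(2M+1)/\gamma\rceil$. We read the base-$t$ digits of $m$, starting from the lowest. For digit $j$, make $O(\log t)$ queries $\beta=b/t^{j+1}$, with $b$ uniform in $\{0,\dots,t-1\}$.

Score each extension $m'$ of the known digits by the mean of $\mathrm{Re}(we^{-2\pi\mathbf im'\beta})$. The expectation is at least $2/3$ for the correct digit. It is at most $1/3$ for the others, since a nontrivial character has mean zero. Hoeffding's inequality and a union bound finish the proof. ∎

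The second tool is a standard consequence of the restricted isometry property.

**Fact 3.4** ([RV08]; [FR13, Chapters 6 and 12]). *Let $I$ be an interval of at most $N$ integers. With probability $1-1/N$, a random set of $K\log^{O(1)}N$ points of $I$ has the following property. Every $v\in\mathbb C^I$ vanishing on the set satisfies $\|v\|\lesssim\|\widehat v\|_1/\sqrt K$, where $\widehat v$ is the unitary DFT on $I$.*

## 4 Sparsification for Discrete Signals

Let $N=2n$. We view $X\in\mathbb C^N$ as the functional $X[Q]=\sum_tX_tQ_t$ on polynomials of degree less than $N$. Let $q$ be a monic polynomial whose roots, called *nodes*, lie on $\mathbb T$. Write $V_q$ for the space of vectors that annihilate all multiples of $q$. It is spanned by the sequences $t^jz^t$, where $z$ is a node and $j$ is less than its multiplicity. Vectors in $V_q$ have *order* at most $\deg q$.

In this section, $A\lessapprox B$ means $A\lesssim B\log^{O(1)}N$.

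**Theorem 4.1** (Discrete sparsification). *Given $X\in\mathbb C^N$, $k$ and $\varepsilon,\delta\in(0,1)$, a deterministic algorithm with running time $\mathrm{poly}(N,\log(1/\delta))$ outputs a vector $Y$ of order $\lessapprox k/\varepsilon$, together with its nodes. For every $X^*$ of order at most $k$,*
$$\|Y-X^*\|\le(1+\varepsilon)\|X-X^*\|+\delta\|X\| .$$

We assume $X\ne0$. We also assume $k/\varepsilon\le N/100$, since otherwise we can return $X$ with $q=z^N-1$.

A *filter* is a polynomial $\Phi$ of degree at most $n$. Let $H_X=(X_{i+j})$ be the $n\times(n+1)$ Hankel matrix of $X$. Then $|X[\Phi R]|\le\|H_X\Phi\|\|R\|$ whenever $\deg R<n$.

Reversing the coefficients of all vectors, polynomials and filters preserves norms and corresponds to $\zeta\mapsto1/\zeta$. Every construction below is made twice: in the closed unit disc, and after reversal in its exterior. We describe only the first copy. Sums over boxes and suprema over $\zeta$ include both.

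### 4.1 Potentials and boxes

Define
$$h(\zeta)=\max(1-|\zeta|,1/n),\qquad p(\zeta)=\sqrt{nh(\zeta)},\qquad\|Q\|_\circ=\sup_\zeta|Q(\zeta)|\sqrt{h(\zeta)/p(\zeta)} .$$
By Cauchy–Schwarz, $|Q(\zeta)|^2\le2\|Q\|^2/h(\zeta)$. Together with Parseval's identity, this gives $N^{-1/2}\|Q\|\le\|Q\|_\circ\le2\|Q\|$.

A *block* $(z,\ell)$ is a node $z$ with multiplicity $\ell$, a power of two. Its *cost* is $\ell$. Its *potential* is
$$w_{z,\ell}(u)=\ell\log_+\frac{\ell}{eN|u-z|}\qquad(u\in\mathbb T),$$
extended to the disc by the Poisson integral. For a multiset $\mathcal A$ of blocks, let $w_{\mathcal A}$ be the total potential and $q_{\mathcal A}$ the polynomial with these nodes.

**Lemma 4.2** (Potentials bound polynomials).

1. *If $q_{\mathcal A}$ divides $Q$, then $|Q(\zeta)|\le\sqrt N\|Q\|e^{-w_{\mathcal A}(\zeta)}$.*
2. *For every $\zeta_0$ and $\Lambda\ge1$, some block of cost $O(\Lambda p(\zeta_0))$ has potential at least $\Lambda$ within distance $h(\zeta_0)/2$ of $\zeta_0$.*

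*Proof.* Fix $u\in\mathbb T$. Take the blocks $(z_i,\ell_i)$ with positive potential at $u$, and let $a=\sum\ell_i$. The Hermite–Genocchi formula for divided differences and Bernstein's inequality give
$$|Q(u)|\le\frac{N^a\|Q\|_\infty}{a!}\prod_i|u-z_i|^{\ell_i}.$$
Since $a!\ge\prod_i(\ell_i/e)^{\ell_i}$, part 1 holds on $\mathbb T$. It extends to the disc because $\log|Q|$ is subharmonic.

For part 2, take $z\in\mathbb T$ nearest to $\zeta_0$. We have $w_{z,\ell}\ge\ell$ on the arc $|u-z|\le\ell/(e^2N)$. Once $\ell$ exceeds a constant, this arc has harmonic measure $\gtrsim\min(1,\ell/p(\zeta_0)^2)$ at the points in question. So $\ell\ge C\Lambda p(\zeta_0)$ suffices. ∎

Fix a small absolute constant $c_0$. Repeatedly quarter $[-1,1]^2$ until each square has diameter $r\le c_0h$ throughout its intersection with the disc. The intersections with nonempty interior are the *boxes*. Each box touches $O(1)$ others.

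For each box $b$, mark a point $\zeta_b$ within $2r$ of all of $b$, with $1-|\zeta_b|\ge r$. Put $h_b=h(\zeta_b)$ and $p_b=p(\zeta_b)$. Squares of one size form a *level*, and there are $O(\log N)$ levels. On a level with $h_b\asymp h$, the marked points lie at distance $\asymp h$ from $\mathbb T$, and $O(1)$ of them lie over any arc of length $h$. So for $u\in\mathbb T$ and $d\ge0$,
$$\sum_{b\text{ in the level}:\ |\zeta_b-u|\ge d}\frac{h}{|\zeta_b-u|^2}\lesssim\frac1{h+d}.\tag{1}$$
Each summand is comparable to the Poisson kernel at $\zeta_b$.

### 4.2 An exact annihilator

**Lemma 4.3.** *Let $q^*$ have $k$ nodes. There are a multiple $\Phi^*$ of $q^*$ of degree at most $n/2$ and a multiset $\mathcal A^*$ of cost $\lessapprox k$ such that*
$$e^{-2-w_{\mathcal A^*}}\le|\Phi^*|\le1\ \text{ on the disc},\qquad\sum_{b:\ |\Phi^*(\zeta_b)|<1/2}p_b\lessapprox k .$$

*Proof.* Let $m=\lfloor n/2\rfloor$. Let $Q_i$ be an orthonormal basis of the multiples of $q^*$ of degree at most $m$. On $\mathbb T$, put $\omega^2=(m+1)^{-1}\sum_i|Q_i|^2$. Then $\sqrt{m+1}\,\omega(u)$ is the largest modulus at $u$ of such a multiple of unit norm. So $\omega\le1$, and $1-\omega^2$ has mean $k/(m+1)$.

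By the Fejér–Riesz theorem, $\omega=|\Phi^*|$ for a polynomial $\Phi^*$ of degree at most $m$ with no zeros in the open disc. It is divisible by $q^*$, because $\omega/|q^*|$ is bounded. Also, $\log|\Phi^*|$ is the Poisson integral of $\log\omega$.

*A lower bound on $\omega$.* Fix $u\in\mathbb T$, and let $d_1\le\dots\le d_k$ be its distances to the nodes $z_j$. Put $L=C\log^2N$. Let $j_0$ be the largest $j$ with $Nd_j<Lj$, or $0$ if there is none. We build a polynomial $A$ with one factor vanishing at each $z_j$.

For $j\le j_0$, use the factor $(z-z_j)/2$. For $j>j_0$, put $s=\lceil4/d_j\rceil$ and
$$B_j(z)=\Big(\frac1s\sum_{t<s}(\bar uz)^t\Big)^{\lceil\log_24k\rceil}.$$
Then $|B_j(z_j)|\le1/(4k)$. Use the factor $(B_j-B_j(z_j))/(1+\frac1{4k})$, whose modulus at $u$ is at least $1-\frac1{2k}$.

Every factor is bounded by $1$ on $\mathbb T$. Since $d_j\ge Lj/N$ for $j>j_0$, we have $\deg A\le k+O(N\log^2N/L)\le m/2$. Multiply $A$ by the unit-norm Dirichlet kernel of degree $\lceil m/2\rceil$ centered at $u$. This shows $\omega(u)\ge|A(u)|/\sqrt2$, and hence
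$$-\log\omega(u)\le2+j_0\log(2N)+\sum_j\log_+\frac1{Nd_j}.\tag{2}$$

*The multiset $\mathcal A^*$.* The blocks $(z_j,4)$ pay for the last sum in (2). For each power of two $a\le k$, consider the points of $\mathbb T$ with at least $a$ nodes within distance $2La/N$. Choose a maximal subset with pairwise distances greater than $4La/N$. It has at most $k/a$ points. Place at each of them a block with $\ell\in[32La,64La)$.

If $a\le j_0<2a$, then $u$ is within $4La/N$ of one of these blocks. Its potential at $u$ is at least $\ell\ge j_0\log(2N)$. So $-\log\omega\le2+w_{\mathcal A^*}$, and the total cost is $O(kL\log N)$. This proves the first claim.

*Counting boxes.* We also have $-\log\omega\le w_0+w_{\mathcal A^*}$, where $w_0=\min(2,-\log\omega)\le3(1-\omega^2)$. Extend $w_0$ harmonically. A box with $|\Phi^*(\zeta_b)|<1/2$ satisfies
$$w_0(\zeta_b)+\sum_{(z,\ell)\in\mathcal A^*}\min(1,w_{z,\ell}(\zeta_b))\ge\log2 .$$
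Fix a level, with $h_b\asymp h$ and $p_b\asymp p$. By (1), $\sum_bw_0(\zeta_b)\lesssim k/(Nh)\lesssim k/p$.

For a block $(z,\ell)$, put $d=\ell p/N$. On $\mathbb T$, its potential is supported within $O(d)$ of $z$ and has integral $O(\ell^2/N)$. There are $O(d/h)$ marked points within $d$ of this support. By (1), the other marked points contribute $O(\ell^2/(Nd))$. Both quantities are $O(\ell/p)$. Multiplying by $p$ and summing over blocks and levels proves the second claim. ∎

### 4.3 Gluing filters

**Lemma 4.4** (Gluing). *Partition the Riemann sphere into finitely many cells with piecewise smooth boundaries. Give each cell a filter with no zero on its closure. At a point $\zeta$ of an oriented edge, let $\kappa_\pm(z)=\Phi_\pm(z)/\Phi_\pm(\zeta)$, where $\Phi_+$ and $\Phi_-$ are the filters on the left and right. Then*
$$X[Q]=\frac1{2\pi\mathbf i}\int_{\rm edges}Q(\zeta)\,c_X(\zeta)\,d\zeta,\qquad c_X(\zeta)=X\Big[\frac{\kappa_+(z)^2-\kappa_-(z)^2}{\zeta-z}\Big].$$
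*The integrand keeps its form under reversal, and for $|\zeta|\le1$,*
$$|c_X(\zeta)|\le\frac{(\|H_X\kappa_+\|+\|H_X\kappa_-\|)(\|\kappa_+\|+\|\kappa_-\|)}{h(\zeta)}.\tag{3}$$

*Proof.* Fix $z$ off the edges. On a cell with filter $\Phi$, consider the form $Q(\zeta)\Phi(z)^2\Phi(\zeta)^{-2}\,d\zeta/(\zeta-z)$. Its only possible pole is $\zeta=z$, with residue $Q(z)$. It is regular at infinity because $\deg Q<2n$, and a filter with no zero at infinity has degree $n$.

Sum Cauchy's formula over the cells and pair the two sides of each edge. Since $\kappa_+(\zeta)=\kappa_-(\zeta)=1$, the result is an identity between polynomials in $z$ of degree less than $N$. Apply $X$ to it. The claim about reversal follows by substituting $1/\zeta$ for $\zeta$.

For (3), factor the difference of squares. If a filter $R$ vanishes at $\zeta$, then $R/(z-\zeta)$ has coefficients $\sum_{j<n}\zeta^jR_{t+1+j}$. So its norm is at most $\|R\|/h(\zeta)$. ∎

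### 4.4 Choosing the nodes

**Proposition 4.5.** *In time $\mathrm{poly}(N,\log(1/\delta))$ one can find $q$, with $\lessapprox k$ nodes, such that for every $X^*$ of order at most $k$ and every multiple $Q$ of $q$,*
$$|X^*[Q]|\lessapprox\sqrt k\,\big(\|X-X^*\|+\delta\|X\|\big)\,\|Q\|_\circ .$$

*Proof.* We run the following three steps for each guess $\eta=2^{-j}\|X\|\ge\delta\|X\|$, with $j\ge0$.

**Step 1: Quiet boxes.** Call a box $b$ *quiet* if some filter satisfies
$$\Phi(\zeta_b)=1,\qquad\frac{\|\Phi\|^2}{h_b}+\frac{k\|H_X\Phi\|^2}{\eta^2p_b}\le C_0,\tag{4}$$
where $C_0$ is a large absolute constant. Testing this is a least-squares problem. The other boxes are *active*.

Every filter satisfies $|\Phi'(\zeta)|\lesssim\|\Phi\|h(\zeta)^{-3/2}$. So we can choose $c_0$, in terms of $C_0$, such that $\Phi(\zeta_b)=1$ and $\|\Phi\|^2\le C_0h_b$ imply $|\Phi|\ge1/2$ on $b$.

**Step 2: Test points.** Let $\vec\Phi=(\Phi_0,\dots,\Phi_n)$ be an orthonormal basis of filters for the quadratic form $\|\Phi\|^2+\|H_X\Phi\|^2/\eta^2$. Put $U(\zeta)=\|\vec\Phi(\zeta)\|$. This is the largest modulus at $\zeta$ of a filter on which the form is at most $1$. In particular, $\delta/2\le U\le\sqrt N$.

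Keep quartering the active boxes until each resulting cell satisfies
$$\sum_{j\ge1}\|\vec\Phi^{(j)}(c)\|\,r^j/j!\le U(c)/(2N).$$
Here $c$ is a point of the cell and $r$ is the diameter of its square. The condition holds if $r\le\delta/N^4$. It also holds if no $\Phi_i$ has a root within $N^3r$ of $c$. So only $N^{O(1)}$ squares of each size are quartered. Hence there are $\mathrm{poly}(N,\log(1/\delta))$ cells, and their total perimeter is $N^{O(1)}$.

Let $\mathcal K$ be the part of the disc within distance $r$ of $c$. On $\mathcal K$ we have $U\asymp U(c)$, and the $\Phi_i$ that is largest at $c$ satisfies $|\Phi_i|\gtrsim U/\sqrt N$. Assign this filter to the cell.

As *test points*, take an $r/(10N^2)$-net of $\mathcal K$ whose points have distance $\gtrsim r/N^2$ from $\mathbb T$. The set $\mathcal K$ is convex, and each of its points lies on a segment of length $r/2$ inside it. By Markov's polynomial inequality, $\max_{\mathcal K}|Q|$ is at most twice the maximum over the net.

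**Step 3: Covering.** For a large constant $C_1$, we seek a cheap multiset $\mathcal A$ with
$$w_{\mathcal A}(\zeta)\ge\Lambda(\zeta):=\log\big(N^{C_1}/U(\zeta)^2\big)\quad\text{at every test point.}\tag{5}$$
The function $z\mapsto w_{z,\ell}(\zeta)$ is a convolution of two symmetric decreasing functions on the circle. So it decreases with the angle between $z$ and $\zeta$. We may therefore restrict the nodes to radial projections of test points: replacing a block by blocks at the two neighboring projections only doubles its cost.

Let $\ell$ range over the $S=O(\log N)$ powers of two up to a budget $k\log^CN$. Solve the linear program
$$\min\sum\ell\,\alpha_{z,\ell}\quad\text{subject to}\quad\alpha\ge0,\quad\sum\alpha_{z,\ell}\min\big(w_{z,\ell}(\zeta),\Lambda(\zeta)\big)\ge\Lambda(\zeta)\ \text{ at every test point.}$$
It is enough to know the coefficients within a constant factor, and a dyadic subdivision of the Poisson integral gives this.

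Multiply the solution by $3S$. For each $\ell$, walk around the circle and place a block whenever the cumulative mass passes an integer. Every arc receives at least its mass minus $2$. We have $\min(w,\Lambda)=\int_0^\Lambda1[w>t]\,dt$, and the sets $\{z:w_{z,\ell}(\zeta)>t\}$ are arcs. So the rounded multiset has $w_{\mathcal A}\ge3S\Lambda-2S\Lambda\ge\Lambda$. Its cost is within a factor $O(\log N)$ of the optimum.

*Accept* $\eta$ if the cost of $\mathcal A$ and $\sum_{b\text{ active}}p_b$ are both within the budget. Output $q=q_{\mathcal A}$ for the smallest accepted $\eta$.

**Every $\eta\ge\|X-X^*\|$ is accepted.** Put $E=X-X^*$. Take $\Phi^*$ and $\mathcal A^*$ from Lemma 4.3 for the nodes of $X^*$. Define
$$\psi_b(z)=\frac{\sum_{t\le n/2}(\bar\zeta_bz)^t}{\sum_{t\le n/2}|\zeta_b|^{2t}},\qquad\nu_b=\int_{\mathbb T}|\psi_b(u)|^2\Big|\sum_tE_tu^{-t}\Big|^2 .$$
Then $\psi_b(\zeta_b)=1$ and $\|\psi_b\|^2\lesssim h_b$, with a constant independent of $c_0$. Also $|\psi_b(u)|\lesssim h_b/|\zeta_b-u|$, so (1) gives $\sum_b\nu_b\lessapprox\|E\|^2$. By Parseval's identity,
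$$\|H_E\psi_b\|^2\le\nu_b,\qquad\|H_X(\Phi^*\psi_b)\|^2=\|H_E(\Phi^*\psi_b)\|^2\le\nu_b .$$

If $|\Phi^*(\zeta_b)|\ge1/2$ and $k\nu_b\le\eta^2p_b$, then $\Phi^*\psi_b/\Phi^*(\zeta_b)$ satisfies (4). So for $\eta\ge\|E\|$ we get $\sum_{b\text{ active}}p_b\lessapprox k$.

For such $\eta$ we also have $\|H_X\Phi^*\|\le\eta$, and hence $U\ge|\Phi^*|/\sqrt2$. This gives $\Lambda\le O(\log N)+2w_{\mathcal A^*}$. So (5) is satisfied by two copies of $\mathcal A^*$ together with one block from Lemma 4.2(2) for each active box. This multiset has cost $\lessapprox k$, so $\eta$ is accepted.

Taking $X^*=0$ shows that $\eta=\|X\|$ is always accepted. Thus the chosen guess satisfies $\eta\le2(\|E\|+\delta\|X\|)$ for every $X^*$.

**The bound for the chosen $\eta$.** Let $\Omega$ consist of the active boxes and the boxes with $|\Phi^*(\zeta_b)|<1/2$. Let $\Omega^+$ also include their neighbors. Then $\sum_{b\in\Omega^+}p_b\lessapprox k$. We apply Lemma 4.4 to $X$ and to $E$, with the following filters.

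| Box | Filter for $X$ | Filter for $E$ |
|---|---|---|
| outside $\Omega$ | $\Phi^*\psi_b$ | $\Phi^*\psi_b$ |
| quiet, in $\Omega$ | the filter in (4) | $\psi_b$ |
| active | the cells and filters of Step 2 | $\psi_b$ |

Subtract the two formulas to get $X^*[Q]$. On an edge between two boxes outside $\Omega$ we have $H_{X^*}\kappa_\pm=0$, so the two contributions cancel.

Consider an edge of an active cell in the formula for $X$. Both of its filters satisfy $\|\kappa\|\le N^{O(1)}/U$ and $\|H_X\kappa\|\le N^{O(1)}(\eta+\|E\|)/U$. By (5) and Lemma 4.2, $|Q|\lesssim N^{1/2-C_1}U^2\|Q\|$ on the edge. The powers of $U$ cancel in (3). For large $C_1$, all these edges together contribute at most $(\eta+\|E\|)\|Q\|_\circ$.

Every remaining edge separates two boxes of $\Omega^+$ and has length $O(h_b)$. A filter $\kappa$ from box $b$ has norm $O(\sqrt{h_b})$, and its image under the relevant Hankel matrix has norm $O(\eta\sqrt{p_b/k}+\sqrt{\nu_b})$. Also $|Q|\lesssim\sqrt{p_b/h_b}\,\|Q\|_\circ$ on the edge. By (3) and Cauchy–Schwarz, these edges contribute at most
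$$O(\|Q\|_\circ)\sum_{b\in\Omega^+}\Big(\frac{\eta p_b}{\sqrt k}+\sqrt{p_b\nu_b}\Big)\lessapprox\sqrt k\,(\eta+\|E\|)\,\|Q\|_\circ .\qquad∎$$

### 4.5 Proof of Theorem 4.1

Start with $q$ from Proposition 4.5. Put $\sigma=\|X-X^*\|+\delta\|X\|$ and $K=(k/\varepsilon)\log^CN$. Let $Y$ be the orthogonal projection of $X$ onto $V_q$, and let $R=X-Y$. The polynomial $Q$ with coefficients $\overline{R_t}$ is a multiple of $q$. Since $\|R\|^2=X[Q]$, the proposition gives $\|R\|\le N^{O(1)}\sigma$ at the start.

Search an $N^{-3}$-net for a point $\zeta$ with $|Q(\zeta)|\sqrt{h(\zeta)/p(\zeta)}>\|R\|/\sqrt K$. If there is one, add to $q$ the block of Lemma 4.2(2) with $\Lambda=\log(2NK)$. By Lemma 4.2(1), the new residual polynomial satisfies $|Q_{\rm new}(\zeta)|\le|Q(\zeta)|/2$. Hence
$$\|R\|^2-\|R_{\rm new}\|^2=\|Q-Q_{\rm new}\|^2\ge\frac{p(\zeta)}{8K}\|R\|^2 .$$
In particular, $p(\zeta)\le8K$. Repeat until there is no such point or the values $p(\zeta)$ sum to at least $CK\log N$. The final order is $\lessapprox k/\varepsilon$.

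If the sum reaches $CK\log N$, then $\|R\|\le\sigma/N\le\varepsilon\sigma$. Otherwise $\|Q\|_\circ\le2\|R\|/\sqrt K$, and Proposition 4.5 gives $|\langle X^*,R\rangle|\le\sqrt\varepsilon\,\sigma\|R\|$. Since $R\perp Y$,
$$\|X-X^*\|^2\ge\|Y-X^*\|^2+\|R\|^2-2\sqrt\varepsilon\,\sigma\|R\|\ge\|Y-X^*\|^2-\varepsilon\sigma^2 .$$
In both cases $\|Y-X^*\|\le(1+\varepsilon)\sigma$. Halving $\delta$ finishes the proof. ∎

## 5 Sparsification for Continuous Signals

This section transfers Theorem 4.1 to continuous time by folding the frequency line.

### 5.1 Random folding

Fix some signals whose total order is at most $P$, where $P\ge(k/\varepsilon)^2$ is an integer above a large constant. Draw $\rho$ uniformly from $[P^{18},2P^{18}]$. Cut $\mathbb R/\rho\mathbb Z$ into $P^3$ equal arcs with a uniformly random rotation. A *lift* of an arc is one of the intervals of $\mathbb R$ above it. With probability $1-O(1/P)$:

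- Every frequency is at distance at least $P^{13}$ from the endpoints of the arcs.
- Frequencies in the same arc lie in the same lift.

The first claim is a union bound. For the second, fix a difference $d$ of two frequencies and an integer $m\ge1$. The event $|d-m\rho|\le2P^{15}$ has probability $O(P^{-3}/m)$. The values of $m$ for which it is possible lie within a constant factor of each other. So each pair fails with probability $O(P^{-3})$.

Let $Y$ be an output of Theorem 4.1 on a grid of rate $\rho$. Its order is at most $P$, and we identify a node $e^{2\pi\mathbf if/\rho}$ with $f$ modulo $\rho$. Move each endpoint by at most $P^{13}/2$, to a point at distance at least $P^{12}/4$ from all nodes. Split $Y=\sum_JY_J$ according to the resulting arcs $J$. Each choice of a lift of $J$ gives a signal $y_J$ with frequencies in that lift and samples $Y_J$.

Fix one lift of each arc, containing the given frequencies if the arc has any. Let $f=\sum_Jf_J$ have order $O(P)$, with frequencies among the given ones and the lifted nodes. By Lemma 3.2,
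$$\|f\|^2,\quad\|f\|_a^2,\quad\sum_J\|f_J\|^2,\quad\sum_J\|f_J\|_a^2\quad\text{agree up to factors }1+O(1/P).\tag{6}$$

### 5.2 Compressing an explicit signal

**Lemma 5.1.** *Given a signal $\widetilde y$ of order $D$, let $P=(2Dk/(\varepsilon\gamma))^{C}$. In time $\mathrm{poly}(P,\log(1/\delta))$ one can compute a signal $y$ of order $(k/\varepsilon)\log^{O(1)}P$, whose frequencies lie within $P^{O(1)}$ of those of $\widetilde y$. For each fixed $x^*$ of order at most $k$, with probability $1-\gamma$,*
$$\|y-x^*\|\le(1+\varepsilon)\|\widetilde y-x^*\|+\delta\|\widetilde y\| .$$

*Proof.* Fold the frequencies of $\widetilde y$ and $x^*$, and apply Theorem 4.1 to the samples of $\widetilde y$. Output $y=\sum y_J$ over the arcs that contain a frequency of $\widetilde y$. The correct lifts of these arcs are known.

Write $x^*=x_1+x_2$, where $x_1$ is the part in these arcs. Use Theorem 4.1 with the samples of $x_1$ as $X^*$. By (6),
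$$\|y-x_1\|\le(1+O(\varepsilon))\|\widetilde y-x_1\|+O(\delta)\|\widetilde y\| .$$
By (6) again, $\|f-x^*\|^2=(1\pm O(\varepsilon))(\|f-x_1\|^2+\|x_2\|^2)$ for both $f=y$ and $f=\widetilde y$. Rescaling $\varepsilon$ and $\delta$ finishes the proof. ∎

## 6 Reconstruction with Polynomial Ratio

From now on, $x^*$ is any signal of order at most $k$ with frequencies in $[-F,F]$. We first fill in a grid from few samples, and then find the correct lifts.

### 6.1 Completing a grid

**Lemma 6.1.** *There is a random set $S$ of $k\log^{O(1)}N$ indices for which the following holds with probability $1-O(\log N/N)$. For all $X=X^*+G$ with $X^*$ of order at most $k$, one can compute from $X_S$, in time $\mathrm{poly}(N,\log(1/\delta))$, a vector $Y$ with*
$$\|Y-X^*\|\le N^{O(1)}(\|G\|+\delta\|X^*\|).$$

*Proof.* Let $\mathcal HZ$ be $H_Z$ with row $i$ multiplied by $(\frac1{i+1}+\frac1{n-i})^{1/2}$, for $0\le i<n$. Then $\|Z\|\le\|\mathcal HZ\|_F\lesssim\sqrt{\log N}\|Z\|$, and $\mathcal HX^*$ has rank at most $k$.

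Partition the first $n$ indices into intervals $I\subseteq[s-1,2s-2]$ for $s=1,2,4,\dots$, and partition the last $n$ symmetrically. For $t\in I$ we have $Z_t=s^{-1}\sum_{i<s}(H_Z)_{i,t-i}$. The first $s$ rows of $H_Z$ have nuclear norm at most $\sqrt s\|\mathcal HZ\|_*$.

The antidiagonal sums of a rank-one matrix of unit norm form a convolution of two unit vectors. The Fourier transform of such a convolution has $L^1$ norm at most $1$. So $Z_I$ is a mixture of sequences $z^t$, $z\in\mathbb T$, of total weight at most $s^{-1/2}\|\mathcal HZ\|_*$. The DFT on $I$ of each such sequence has $\ell_1$ norm $O(\sqrt s\log N)$. Hence $\|\widehat{Z_I}\|_1\lesssim\log N\,\|\mathcal HZ\|_*$.

Choose $S$ by Fact 3.4 in each interval, with $K=Ck\log^4N$. Every $Z$ vanishing on $S$ then satisfies
$$\|\mathcal HZ\|_F\le\|\mathcal HZ\|_*/(4\sqrt{2k}).\tag{7}$$

Use the ellipsoid method to minimize $\|\mathcal HY\|_*$ subject to $Y_S=X_S$, up to additive error $\delta\|X_S\|$. The vector $X^*+G_S$ is feasible, and $Z=Y-X^*-G_S$ vanishes on $S$. We use the standard inequality
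$$\|A+B\|_*\ge\|A\|_*+\|B\|_*-2\sqrt{2k}\|B\|_F\qquad(\operatorname{rank}A\le k).$$
It gives
$$\|\mathcal HZ\|_*\le2\sqrt{2k}\|\mathcal HZ\|_F+2\|\mathcal HG_S\|_*+\delta\|X_S\| .$$
By (7), the first term on the right is at most half of the left side. The lemma follows. ∎

### 6.2 Locating the lifts

**Lemma 6.2.** *Let $\eta=\|g\|+\delta\|x^*\|$. From $\widetilde O(k)\log F$ nonadaptive samples, in time $\mathrm{poly}(k,\log F,\log(1/\delta))$, one can compute a signal $y$ of order $\widetilde O(k)$ with frequencies bounded by $F+(2k)^{O(1)}$. With probability $0.99$, it satisfies $\|y-x^*\|\le(2k)^{O(1)}\eta$.*

*Proof.* Fold with $P=Ck^2$, draw $S$ from Lemma 6.1, and condition on both succeeding. Given an offset $a$, we complete the grid by Lemma 6.1, apply Theorem 4.1 with $\varepsilon=1/2$, and split the result into parts $Y^a_J$.

If $a$ is uniform on a unit interval, then $\mathbb E\|g\|_a^2\le\|g\|^2$. So $\|g\|_a\le100\|g\|$ with probability $1-10^{-4}$. In that case (6) shows that every $Y_J^a$ is within $R\eta$ of $x_J^*$ in the grid norm, where $R=P^{O(1)}$.

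Call $J$ *large* if $\|x_J^*\|>1000R\eta$. Let $\varphi\in[0,\rho)$ be the center of the unmoved arc $J$. Let $\varphi+m_J\rho$ be the center of its correct lift, so $|m_J|\le F/\rho+2$. The signal $v(t)=e^{-2\pi\mathbf i(\varphi+m_J\rho)t}x_J^*(t)$ has frequencies $O(P^{15})$. For $\beta\in[0,1)$, its samples at offsets $a$ and $a+\beta$ differ in grid norm by at most $\|v'\|/\rho=O(P^{-3})\|v\|$.

So for large $J$ and a fresh uniform $a\in[0,1]$, the phase of
$$e^{-2\pi\mathbf i\varphi\beta/\rho}\,\langle Y_J^{a+\beta},Y_J^a\rangle$$
estimates $e^{2\pi\mathbf im_J\beta}$ with expected error at most $1/3$. Apply Lemma 3.3 with $\gamma=P^{-2}$, using the same $O(\log(FP))$ queries for all arcs. This finds $m_J$ for every large arc.

Take one more random offset, and output $y=\sum_Jy_J$ with the decoded lifts, restricted to the allowed range. For a large arc, $\|y_J-x_J^*\|\lesssim R\eta$. For any other arc, both $\|x_J^*\|$ and $\|y_J\|$ are $O(R\eta)$, by Lemma 3.2(1). Summing over the arcs proves the lemma. ∎

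## 7 High-Accuracy Fourier Interpolation

This section lowers the ratio to $1+\varepsilon$. The algorithm does not know $\|g\|$ and cannot estimate it from samples, so the thresholds are chosen from the data.

### 7.1 Estimating Fourier coefficients

The next lemma uses standard hashing, as in [HIKP12]. We write $c_{-K}$ for $c$ with its $K$ largest entries removed.

**Lemma 7.1.** *Let $r$ be a function on $[0,1]$ with $|r|\le A$ and Fourier coefficients $c_m$. Put $\sigma=\|c_{-K}\|/\sqrt K+A/K$. From $K\,\mathrm{polylog}(K/\gamma)\log M$ nonadaptive samples, in polynomial time, one can compute a $\mathrm{poly}(K/\gamma)$-sparse vector $\widetilde c$ supported on $[-M,M]$. With probability $1-\gamma$, it satisfies $|\widetilde c_m-c_m|\le\sigma$ for all $|m|\le M$.*

*Proof.* Extend $r$ periodically, and let $s=\lceil CK\rceil$. Let $G$ be the $\lceil\log_2s\rceil$-fold convolution of the uniform distribution on $\{0,\dots,s-1\}$, and put $\widehat G(\theta)=\sum_jG_je^{2\pi\mathbf ij\theta}$. Then $\int|\widehat G|^2\le1/s$, and $|\widehat G|\le1/s$ at distance at least $1/s$ from $\mathbb Z$. For uniform $a,\alpha\in[0,1]$, define
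$$Z_a(\theta)=\sum_jG_j\,r(a+j\alpha)e^{-2\pi\mathbf ij\theta}.$$
For fixed $m$,
$$\mathbb E_a|Z_a(m\alpha)-c_me^{2\pi\mathbf ima}|^2=\sum_{m'\ne m}|c_{m'}|^2|\widehat G((m'-m)\alpha)|^2 .$$
Each $(m'-m)\alpha$ is uniform modulo $1$. Use a union bound for the $K$ largest coefficients and Markov's inequality for the others. With probability $0.99$ over $\alpha$, the sum is at most $(\sigma/1000)^2$. Rounding $m\alpha$ to a grid of spacing $1/\mathrm{poly}(K)$ changes $Z_a$ by at most $\sigma/1000$.

Suppose $|c_m|>\sigma$ and $\alpha$ is as above. At the rounded point $\theta$, the phase of $Z_{a+\beta}(\theta)\overline{Z_a(\theta)}$ is a valid answer for Lemma 3.3. Run that lemma at every grid point, for $O(\log(K/\gamma))$ values of $\alpha$. There are at most $2K$ such indices $m$, and the resulting list contains all of them with probability $1-\gamma/2$.

Estimate each listed $c_m$ by the coordinatewise median of $O(\log(K/\gamma))$ fresh values $e^{-2\pi\mathbf ima}Z_a(m\alpha)$. Set the other entries to zero. ∎

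### 7.2 Regression with leading constant one

**Lemma 7.2.** *From $\widetilde O(K/\gamma)\log M$ nonadaptive samples of $r\in L^2[0,1]$, in polynomial time, one can compute a trigonometric polynomial $u$ of degree at most $M$ with $\mathrm{poly}(K/\gamma)$ terms. With probability $1-O(\gamma)$, every trigonometric polynomial $v$ of degree at most $M$ satisfies*
$$\|u-v\|^2\le\|r-v\|^2+O(\|\widehat v\|_1^2/K).$$

*Proof.* Put $B=\|\widehat v\|_1\ge\|v\|_\infty$. Let $A$ be the maximum of $|r|$ over $m_0=\lceil K\ln(1/\gamma)\rceil$ uniform samples. With probability $1-2\gamma$, the set $\{|r|>A\}$ has measure at most $1/K$, and $\{|r|\ge A\}$ has measure at least $\gamma/m_0$.

Project the values of $r$ onto the disc of radius $A$. If $A\ge B$, this does not increase $|r-v|$. Otherwise it increases $\|r-v\|^2$ by at most $4B^2/K$. So we may assume $|r|\le A$. If $A=0$, output zero.

Put $K_1=\lceil4m_0/\gamma\rceil$, and obtain $\widetilde c$ from Lemma 7.1 with parameter $100K_1$. Let $u_\tau$ have the coefficients $\widetilde c_m(1-\tau/|\widetilde c_m|)_+$, and define
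$$J(\tau)=\|r-u_\tau\|^2+\tau\|\widehat u_\tau\|_1 .$$
Try $\tau=4A,2A,A,\dots$, estimating the first term from $O(K_1\log(K_1/\gamma))$ fresh uniform samples. Output $u=u_\tau$ for the first $\tau$ at which the estimate of $J(\tau)$ is at least $K_1\tau^2$.

Consider $\tau\ge A/(8K_1)$. If $\|\widehat u_\tau\|_1\ge K_1\tau$, the test accepts and $J(\tau)\ge K_1\tau^2$. Otherwise $|r-u_\tau|\le9K_1\tau$, and the Chernoff bound applies. So with probability $1-\gamma$, for all these $\tau$, acceptance implies $J(\tau)\ge K_1\tau^2/2$ and rejection implies $J(\tau)<2K_1\tau^2$.

The search stops in this range. Indeed, either $\|\widehat u_\tau\|_1\ge A/2$, or $|r-u_\tau|\ge A/2$ on $\{|r|=A\}$. So $J(\tau)\ge\min(\tau A/2,A^2/K_1)$, which is at least $2K_1\tau^2$ once $\tau\le A/(4K_1)$.

At the accepted $\tau$, the error $\sigma$ of Lemma 7.1 is at most $\tau/2$. This is clear for $\tau=4A$. Otherwise $J(2\tau)<8K_1\tau^2$. So $c$ is the sum of a vector of $\ell_2$ norm at most $\sqrt{8K_1}\,\tau$ and a vector of $\ell_1$ norm at most $4K_1\tau$. This gives $\sigma\le(\sqrt{0.08}+0.04+0.08)\tau\le\tau/2$.

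It follows that $\mathrm{Re}\langle r-u,u\rangle\ge\frac\tau2\|\widehat u\|_1$ and $|\langle r-u,v\rangle|\le\frac32\tau B$. Therefore
$$\|r-v\|^2\ge\|u-v\|^2+J(\tau)-3\tau B\ge\|u-v\|^2-\frac{9B^2}{2K_1}.\qquad∎$$

### 7.3 The $(1+\varepsilon)$-approximate algorithm

**Lemma 7.3** (One round). *Let $y$ be given, and suppose $v=x^*-y$ has order at most $D$ and frequencies bounded by $F_1\ge2$. For $\xi,\gamma\in(0,1/2)$, one can compute $\widetilde y$ in polynomial time from $\widetilde O(D/(\xi\gamma))\log F_1$ nonadaptive samples. The signal $\widetilde y-y$ has order $\mathrm{poly}(D/(\xi\gamma))$ and frequencies bounded by $F_1\,\mathrm{poly}(D/(\xi\gamma))$. With probability $1-\gamma$,*
$$\|\widetilde y-x^*\|^2\le(1+O(\xi))\|g\|^2+O(\xi)\|v\|^2 .$$

*Proof.* Choose a power of two $s_0\asymp c\xi^2/D^2$, with $c$ small. Partition $[s_0,1-s_0]$ into the intervals $[s,2s]$, for $s=s_0,2s_0,\dots,1/4$, and their reflections. By Lemma 3.1(1), $v$ has norm at most $\xi\|v\|/2$ outside these $O(\log(D/\xi))$ intervals.

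On an interval $I$ of length $s$, write $v$ as in Lemma 3.1(3). Replace each exponential by the $\Delta$ largest terms of its Fourier series on $I$. These terms have $\ell_1$ norm $O(\log\Delta)$ and relative error $O(\Delta^{-1/2})$.

Then discard the terms of degree greater than $M$. By integration by parts, the part of $v$ of such degree has $L^2(I)$ norm $O(\|v\|_\infty/\sqrt M+\|v'\|/M)$. Take $\Delta=\mathrm{poly}(D/\xi)$ and $M=F_1\,\mathrm{poly}(D/\xi)$. We obtain trigonometric polynomials $v_I$ on the intervals such that $\widetilde v=\sum_I1_Iv_I$ satisfies
$$\|\widetilde v-v\|\le\xi\|v\|,\qquad|I|\,\|\widehat v_I\|_1^2\lesssim D\log^2(D/\xi)\|v\|^2 .$$

Apply Lemma 7.2 to $r=x-y=v+g$ on each rescaled interval. Use $K=C(D/\xi)\log^3(D/\xi)$, and divide the failure probability among the intervals. The piecewise function $u=\sum_I1_Iu_I$ satisfies
$$\|u-\widetilde v\|^2\le\|r-\widetilde v\|^2+\xi\|v\|^2\le(\|g\|+\xi\|v\|)^2+\xi\|v\|^2 .$$

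Each $u_I$ has polynomially many terms, so $\|u_I\|_\infty\le\mathrm{poly}(D/(\xi\gamma))\|u\|$. Replace each $1_I$ by a Fourier partial sum on $[0,1]$ of degree $\mathrm{poly}(D/(\xi\gamma))$. This changes $u$ by at most $\xi\|u\|\lesssim\xi(\|g\|+\|v\|)$. Let $\widetilde y$ be $y$ plus the resulting signal. The bound follows from $(a+\xi b)^2\le(1+\xi)a^2+2\xi b^2$. ∎

**Theorem 7.4** (Samples and sparsity independent of $\delta$). *Theorem 1.1(b) holds with probability $0.95$ for every $x^*$ of order at most $k$ with frequencies in $[-F,F]$.*

*Proof.* We may assume $\delta\le\varepsilon\le1/4$. Put $\eta=\|g\|+\delta\|x^*\|$, and start from the signal of Lemma 6.2. In each round, apply Lemma 7.3 with a small constant $\xi$, and then Lemma 5.1 with accuracy parameter $1/2$. Use fresh samples and $\gamma=c/\log(2k)$.

A round keeps the order at $\widetilde O(k)$, and it takes an error $e$ to at most $e/2+O(\eta)$. So after $O(\log2k)$ rounds the error is $O(\eta)$. Run one more round with both $\xi$ and the accuracy parameter equal to $\varepsilon$. This gives a signal $y$ of order $\widetilde O(k/\varepsilon)$ with $\|y-x^*\|\le(1+O(\varepsilon))\|g\|+O(\delta)\|x^*\|$.

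Each round before the last multiplies the frequency bound by $(2k)^{O(1)}$. So $\log F_1\le\log F+O(\log^22k)$ throughout, and the total number of samples is $\widetilde O(k/\varepsilon)\log F$. The sample positions depend only on these a priori bounds. In particular, they do not depend on the data or on $\delta$.

Finally, replace each factor $t^j$ in $y$ by $((e^{2\pi\mathbf i\beta t}-1)/(2\pi\mathbf i\beta))^j$, which differs from it by at most $\pi j\beta$ on $[0,1]$. Choose $\beta>0$ from the coefficients of $y$ so that the total change is at most $\delta\|y\|$. The number of frequencies is at most the order of $y$. Rescaling $\varepsilon$ and $\delta$ finishes the proof. ∎

## 8 Removing the Additive Term

It now suffices to find a sparse first approximation with an exponential ratio, in time independent of the signal-to-noise ratio.

**Lemma 8.1** (Prony's method with real frequencies). *From $2k$ nonadaptive samples, using $\mathrm{poly}(k)$ operations and the roots of one polynomial of degree at most $k$, one can compute a signal $y_0$ of order $O(k\log2k)$ with frequencies $O(kF)$. With probability $0.99$, it satisfies $\|y_0-x^*\|\le F^{\mathrm{poly}(k)}\|g\|$.*

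*Proof.* Let $\sigma=1/(8kF)$, and draw $a$ uniformly from $[0,1/2]$. Put $X_j=x(a+j\sigma)$ for $0\le j<2k$, and $X_j^*=x^*(a+j\sigma)$ for all $j\ge0$. Let $\nu$ be the Euclidean norm of the noise in the samples. With probability $0.99$, $\nu\le20\sqrt k\|g\|$. Let $q^*$ be a node polynomial of degree $k$ for $X^*$, with nodes within angle $\pi/4$ of $1$.

All polynomials below have degree $\mathrm{poly}(k)$, and $A\preceq B$ means $A\le2^{\mathrm{poly}(k)}B$. We use two facts about a monic polynomial $W$ with roots in $|z|\le2$. First, dividing $Q$ by $W$ gives a quotient and a remainder of norm $\preceq\|Q\|$. Second, if $f$ is holomorphic on a region $\Gamma$ whose boundary avoids the roots, then Hermite's formula
$$Q(z)=\frac1{2\pi\mathbf i}\oint_{\partial\Gamma}\frac{f(\zeta)}{W(\zeta)}\cdot\frac{W(\zeta)-W(z)}{\zeta-z}\,d\zeta\tag{8}$$
interpolates $f$ at the roots inside $\Gamma$ and $0$ at the other roots, with multiplicity. For the regions used below, it gives $\|Q\|\preceq\max_{\partial\Gamma}|f/W|$.

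**Step 1: Complex nodes.** Find a nonzero polynomial of degree at most $k$ in the kernel of the $k\times(k+1)$ Hankel matrix of $X$. Using its roots, write it up to scale as $r\,r_{\rm out}$. Here $r$ is monic with the roots in $|z|\le2$, and $r_{\rm out}=\prod_{|\lambda|>2}(1-z/\lambda)$.

Given $Q$, let $Q_1$ interpolate $Q/r_{\rm out}$ at the roots of $q^*$. Formula (8) on $|z|\le3/2$ gives $\|Q_1\|\preceq\|Q\|$. Since $\deg Q_1<k$,
$$|X^*[rQ]|=|(X^*-X)[r\,r_{\rm out}Q_1]|\preceq\nu\|Q\| .$$
So the functional $Z[Q]=X[Q\bmod r]$ satisfies $|(Z-X^*)[Q]|\preceq\nu\|Q\|$.

**Step 2: Constraints.** Let $q_0$ be obtained from $r$ by moving each root to a nearest point of $\mathbb T$. Around each root $\lambda\notin\mathbb T$ of $r$, draw the closed disc of radius $d(\lambda)/(8k)$, where $d$ is the distance to $\mathbb T$. Let $\Gamma$ range over the components of the union of these discs. Choose a root $\lambda_\Gamma$ in each.

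For $z\in\mathbb T$, the distance $|\zeta-z|$ varies by a factor of at most $4/3$ over $\zeta\in\Gamma$. In particular, $\Gamma$ has diameter at most $d(\lambda_\Gamma)/3$. On $\partial\Gamma$ we have $|q_0|\le(8k+1)^k|r|$.

The functional $Z$ is a combination of derivatives at the roots of $r$. Let $Z_\Gamma$ be its part at the roots in $\Gamma$, and put
$$A_\Gamma=\max_{j<k}|Z_\Gamma[f_j]|,\qquad f_j(z)=\big((z-\lambda_\Gamma)/d(\lambda_\Gamma)\big)^j .$$
Applying (8) in the variable $(z-\lambda_\Gamma)/d(\lambda_\Gamma)$, with the roots in $\Gamma$, shows that $|Z_\Gamma[Q]|\preceq A_\Gamma\max_\Gamma|Q|$.

Applying (8) with $W=rq^*$ and $f=f_j$ gives a polynomial $Q$ with $Z[Q]=Z_\Gamma[f_j]$ and $X^*[Q]=0$. Hence
$$A_\Gamma\,|q_0(\lambda_\Gamma)\,q^*(\lambda_\Gamma)|\preceq\nu .\tag{9}$$

**Step 3: Real nodes.** We find $q_1$ with $O(k\log2k)$ nodes such that (9) holds with $q_1$ in place of $q^*$. Ignore the components with $A_\Gamma=0$. The candidate nodes are the projections of the points $\lambda_\Gamma$ to $\mathbb T$. Moving a node of $q^*$ to its nearest candidate at most triples its distance to each $\lambda_\Gamma$.

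Put $G(\Gamma,z)=\log(3/|\lambda_\Gamma-z|)\ge0$ and $a_\Gamma=\log(A_\Gamma|q_0(\lambda_\Gamma)|)$. For a multiset of candidates, let $\pi_\Gamma=\sum_zG(\Gamma,z)$, and call $\max_\Gamma(a_\Gamma-\pi_\Gamma)$ its *value*. Let $v^*$ be the least value of a multiset of size $k$, attained with sums $\pi^*_\Gamma$. It suffices to find a multiset of size $O(k\log2k)$ and value at most $v^*$.

Only the components with $a_\Gamma>v^*$ matter, and if there are none the empty multiset works. Among these components, let $a_0=\min a_\Gamma$ and $t^*=\min\pi^*_\Gamma\ge a_0-v^*$. Since $t^*$ is a sum of $k$ entries of $G$, some number $t=2^iG(\Gamma,z)$ with $0\le i\le\lceil\log_2k\rceil$ lies in $[t^*,2t^*]$. The demands $D_\Gamma=a_\Gamma-a_0+t$ then satisfy
$$a_\Gamma-v^*\le D_\Gamma\le3\pi_\Gamma^* .$$

So $3k$ candidates can meet all demands. Greedily increase the submodular function $\sum_{a_\Gamma\ge a_0}\min(1,\pi_\Gamma/D_\Gamma)$. Each step removes at least a $1/(3k)$ fraction of its deficit. After $\lceil3k\ln2k\rceil$ steps, half of every demand is met, and we double the multiset. Try all $\mathrm{poly}(k)$ pairs $(a_0,t)$ with $t>0$, and keep the multiset of least value.

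**Step 4: Extrapolation.** Let $q=q_0q_1$. The part of $Z$ on $\mathbb T$ annihilates multiples of $q_0$, so $|Z[qQ]|\preceq\nu\|Q\|$. Hence $Y[Q]=Z[Q\bmod q]$ satisfies $|(Y-X^*)[Q]|\preceq\nu\|Q\|$.

Define $z^s$ with a branch cut in the left half-plane, at distance $1/\mathrm{poly}(k)$ from the nodes of $q$. Put $y_0(a+s\sigma)=Y[z^s]$. This signal has order at most $\deg q$ and frequencies $O(1/\sigma)$. We also have $x^*(a+s\sigma)=X^*[z^s]$.

For real $|s|\le1/\sigma$, interpolate $z^s$ at the roots of $qq^*$ by (8), using discs of radius $\sigma/\mathrm{poly}(k)$ around them. On these discs $|z^s|=O(1)$, so the interpolant has norm at most $F^{\mathrm{poly}(k)}$. Thus $|y_0-x^*|\le F^{\mathrm{poly}(k)}\nu$ on $[0,1]$. ∎

**Theorem 8.2** (Relative-error interpolation). *Theorem 1.1(a) holds for every $x^*$ of order at most $k$ with frequencies in $[-F,F]$.*

*Proof.* Compute $y_0$ by Lemma 8.1, and let $R=F^{\mathrm{poly}(k)}$ be its ratio. The signal $x^*-y_0$ has order $O(k\log2k)$ and frequencies $O(kF)$. Apply Theorem 7.4 to $x-y_0$, with fresh samples, accuracy $\varepsilon/2$ and $\delta=\varepsilon/(2R)$. Add $y_0$ to the output. The error is at most
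$$(1+\varepsilon/2)\|g\|+\delta R\|g\|=(1+\varepsilon)\|g\| .$$
The number of samples and the order do not depend on $\delta$. The running time is polynomial because $\log(1/\delta)=\mathrm{poly}(k)\log F+\log(2/\varepsilon)$. ∎

## 9 Lower Bounds

This section proves Theorem 1.2.

**The hard instance.** Let $K=\lfloor k/(100\varepsilon)\rfloor\ge k$. Draw $m_1,\dots,m_K$ independently and uniformly from $\{1,\dots,\lfloor F\rfloor\}$. Divide $[0,1]$ into very short equal cells. On each cell, let $x$ equal the value of $\sum_je^{2\pi\mathbf im_jt}$ at the left endpoint, plus an independent complex Gaussian of variance $K$.

With probability $0.99$, the $m_j$ are $\sqrt F$-separated, $\|x\|^2\le2.1K$, and $\mathrm{Re}\,\widehat x(m_j)\ge0.99$ for all $j$. Independently, draw a uniform $k$-subset $A\subseteq[K]$, and put
$$x^*(t)=\frac{2K}k\sum_{j\in A}e^{2\pi\mathbf im_jt},\qquad g=x-x^* .$$
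The output $y$ is independent of $A$.

On the event above, $\|x^*\|^2=4K^2/k$ and $\|g\|^2\le\|x^*\|^2-1.8K$. If the algorithm succeeds, then
$$\|y-x^*\|^2\le\|g\|^2+5\varepsilon\|x^*\|^2\le\|x^*\|^2-K .$$
Expanding the left side gives $\frac{4K}k\sum_{j\in A}|\widehat y(m_j)|\ge K+\|y\|^2$. With probability at least $3/4$ over all the randomness except $A$, this holds for at least half of the sets $A$. Averaging over $A$ then gives
$$\sum_{j\le K}|\widehat y(m_j)|\ge(K+\|y\|^2)/8\ge\sqrt K\|y\|/4 .$$

In particular, $y\ne0$. Let $\mathcal L=\{m:|\widehat y(m)|\ge\|y\|/(8\sqrt K)\}$. It has at most $64K$ elements, and by Cauchy–Schwarz it contains at least $K/64$ of the $m_j$.

**Output order.** Suppose $y$ has order less than $K/64$. Then some $m_j\in\mathcal L$ is at distance at least $\sqrt F/2$ from all frequencies of $y$. Lemma 3.2 gives $|\widehat y(m_j)|\lesssim K^4F^{-1/4}\|y\|$, a contradiction.

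This bound holds for any running time. So it also excludes ratio $1+\varepsilon$ with exactly $k$ output frequencies, which is claimed in exponential time in Appendix B of [GSS+22].

**Samples.** Each sampled cell is a Gaussian channel with signal-to-noise ratio at most one. So $S$ nonadaptive samples carry at most $S\ln2$ nats about $(m_j)$. A list of size $64K$ that is independent of $(m_j)$ contains $K/64$ of them with probability at most
$$2^K(64K/\lfloor F\rfloor)^{K/64}=F^{-\Omega(K)} .$$
The list $\mathcal L$ does so with probability at least $3/4$. The data processing inequality gives $S=\Omega(K\log F)$.

**Polynomial amplitudes.** Let $x(t)=t$. There are $2$-Fourier-sparse signals $x_n^*$ with $\|x-x_n^*\|\to0$. The distribution of the output on $x$ does not depend on $n$. So a guarantee with $\delta=0$ and a finite ratio forces $y=x$ with probability $0.9$. But $x$ is not Fourier-sparse. ∎
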